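\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Aut{\textnormal{Aut}}
\def\dd{\bar d}

\begin{document}

\title{Counting subgraphs in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Saito \cite{Sa} conjectured that in a hyperbolic group, and in a mapping class group with suitable generators, the densities of finite subgraphs in large balls have only finitely many joint limits. Calegari and Fujiwara \cite{CF} proved the corresponding finiteness for the ``opposite series'' of a vertex-transitive hyperbolic graph, and left the conjecture open.

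We count subgraphs in those graphs, and in every Cayley graph of every acylindrically hyperbolic group. Each count is a periodic function times an exponential, up to an exponentially smaller error, and one period serves for all subgraphs (Theorem~\ref{theorem:periodicity}). This proves Saito's conjecture, for arbitrary generators (Theorem~\ref{theorem:finiteness}, Corollary~\ref{corollary:saito}). It also shows that acylindrically hyperbolic groups have purely exponential growth, which Ding and Yang \cite{DY} record as open. By their work, a conjecture of Antol\'in and Ciobanu follows (Corollary~\ref{corollary:conjugacy}). Two constructions show that the results are sharp: every period occurs, already for virtually free groups (Theorem~\ref{theorem:every}), and a general finitely generated group can have infinitely many opposite series (Theorem~\ref{theorem:infinite}).

\section{Generating functions of Cayley graphs and hyperbolike graphs}

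\begin{definition}[hyperbolike graph \cite{CF}]
A connected, locally finite graph $X$ is \emph{hyperbolike} if it is Gromov hyperbolic and vertex-transitive. We give each edge both directions, and put $G=\Aut(X)$.
\end{definition}

\begin{definition}[Cayley graph]
Let $S\not\ni1$ be a finite set which generates a group $G$ as a monoid. As in \cite{Sa}, we do not assume $S=S^{-1}$. The \emph{Cayley graph} $X$ has a directed edge labeled $s$ from $g$ to $gs$, for all $g\in G$ and $s\in S$.
\end{definition}

\begin{definition}[acylindrically hyperbolic group \cite{Os}]
An isometric action is \emph{acylindrical} if for each $r$ there are $D$ and $N$ so that, given two points at distance at least $D$, at most $N$ group elements move both by at most $r$. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space.
\end{definition}

\begin{example}
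The class contains non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed orientable surfaces of genus at least $2$, and $\textnormal{Out}(F_n)$ for $n\ge2$; see \cite{Os}. All its members contain non-abelian free groups.
\end{example}

From now on $X$ is an infinite Cayley graph or hyperbolike graph, with base vertex $x$ (the identity, in a Cayley graph). Paths are directed. We write $|\gamma|$ for the length of a path, $\gamma_i$ for its vertices, and $\gamma[i,j]$ for its subpaths. Let $d(y,z)$ be the least length of a path from $y$ to $z$; a path of this length is a \emph{geodesic}. The function $\dd(y,z)=\max(d(y,z),d(z,y))$ is a metric, and $\dd\le\kappa d$ for some integer $\kappa$. Closed $\dd$-neighborhoods are written $N_r(\cdot)$, and $|N_r|$ is the size of the $r$-neighborhood of a vertex. A reader interested only in symmetric generating sets may put $\dd=d$ and $\kappa=1$.

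Let $X_n$ and $X_{=n}$ be the sets of vertices $y$ with $d(x,y)\le n$ and $d(x,y)=n$. Their sizes are submultiplicative, so
$$\lambda:=\lim|X_n|^{1/n}=\lim|X_{=n}|^{1/n}$$
exists, and $|X_{=n}|\ge\lambda^n$. For a finite connected graph $Y$, let $(Y|X_n)$ be the number of embeddings of $Y$ as an induced subgraph of $X_n$, and put
$$b_Y(t)=\sum_n(Y|X_n)t^n.$$
In a Cayley graph, $Y$ carries directions and labels, which embeddings must respect.

\begin{definition}[local function]
The \emph{$r$-profile} of a vertex $y$ is the function $d(x,\cdot)-d(x,y)$ on $N_r(y)$. A \emph{local function} of radius $r$ is a $G$-invariant real function $\Phi$ of pairs $(y,f)$, where $f:N_r(y)\to\Z$. We write $\Phi(y)$ for its value when $f$ is the $r$-profile of $y$.
\end{definition}

Profiles take values in $[-r,r]$, so they fall into finitely many $G$-orbits, and $\Phi(y)$ is bounded. The indicator function of the dead ends is an example.

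\begin{theorem}[Periodicity]\label{theorem:periodicity}
Let $X$ be a Cayley graph of a finitely generated acylindrically hyperbolic group, or a hyperbolike graph with $\lambda>1$. There are an integer $p\ge1$ and a number $\theta\in(1/\lambda,1)$ with the following properties.
\begin{enumerate}
\item For each local function $\Phi$ there is a $p$-periodic function $c_\Phi$ with
$$\sum_{y\in X_{=n}}\Phi(y)=c_\Phi(n)\lambda^n+O\bigl((\theta\lambda)^n\bigr).$$
\item For each finite connected graph $Y$ which embeds in $X$ there is a positive $p$-periodic function $c_Y$ with
$$(Y|X_n)=c_Y(n)\lambda^n+O\bigl((\theta\lambda)^n\bigr).$$
\end{enumerate}
In particular the growth is purely exponential: $\lambda^n\le|X_n|\le C\lambda^n$ for some $C$.
\end{theorem}

For hyperbolic groups, rationality of the growth series is due to Cannon \cite{Ca}, rationality of $b_Y$ to Epstein, Iano-Fletcher and Zwick \cite{EIZ}, and purely exponential growth to Coornaert \cite{Co}. These results are extended to hyperbolike graphs in \cite{CF}, where (2) is deduced for each $Y$ separately. Yang \cite{Ya} proved purely exponential growth when the Cayley graph itself has a strongly contracting element, which covers relatively hyperbolic groups. For general acylindrically hyperbolic groups the closest work is \cite{DY}, which shows that generic elements make linear progress in an auxiliary hyperbolic space.

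\begin{example}
Rationality fails in our generality. The five-dimensional Heisenberg group has a generating set with transcendental growth series \cite{St}, and hence so does its free product with $\Z$. What survives, by Theorem~\ref{theorem:periodicity}, is meromorphic continuation past the circle of convergence, with simple poles at $p$-th roots of $\lambda^{-p}$.
\end{example}

Let $G$ be acylindrically hyperbolic and $S=S^{-1}$. Ding and Yang prove that the number of conjugacy classes meeting $X_n$ is comparable to $|X_n|/n$, and that the generating function of these numbers is transcendental provided the growth is purely exponential \cite[Theorem D and Corollary 1.6]{DY}. We therefore obtain the following, whose last assertion was conjectured in \cite{AC}.

\begin{corollary}\label{corollary:conjugacy}
For any finite symmetric generating set of an acylindrically hyperbolic group, the number of conjugacy classes meeting $X_n$ is comparable to $\lambda^n/n$, and the conjugacy growth series is transcendental.
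\end{corollary}

No other result below depends on \cite{DY}.

\section{Proof of the Periodicity Theorem}\label{section:proof}

We first describe the difficulty informally. In a hyperbolic graph, the profile at a vertex carries enough information to continue a geodesic, so a finite matrix does the counting. In general this is false: a shortcut can leave a geodesic in the distant past and return in the distant future. However, a typical geodesic has many vertices which no competitor can avoid. We cut the geodesic at such vertices and record the profile only there. The result is again a finite matrix, whose entries are now power series with a radius of convergence larger than $1/\lambda$.

This is modeled on Kesten's decomposition of self-avoiding walks into bridges \cite{Kes}, and on the cone points of Ornstein--Zernike theory \cite{CIV}. The weights that correct for multiple geodesics are those of \cite{CF}.

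\subsection{Gauges}

Let $\rho$ be a pseudo-metric on the vertices. A geodesic which starts or ends at $o$ is \emph{$(\epsilon,K)$-brisk at $o$} if, for each $i$, its vertex $i$ steps from $o$ has $\rho$-distance at least $\epsilon i-K$ from $o$.

\begin{definition}[gauge]
A \emph{gauge} is a $G$-invariant pseudo-metric $\rho\le d$ with three properties.
\begin{enumerate}
\item[(G1)] For each $\epsilon>0$ there is $K_\epsilon$ so that, for every geodesic $\gamma$ and every subdivision $0=n_0\le\dots\le n_k=n=|\gamma|$,
$$\sum_{i=1}^k\rho(\gamma_{n_{i-1}},\gamma_{n_i})\le\rho(\gamma_0,\gamma_n)+\epsilon n+K_\epsilon k.$$
\item[(G2)] There are $\epsilon_0\in(0,1)$ and $\eta>0$ so that, for all large $n$, at most $\lambda^ne^{-\eta n}$ vertices $y\in X_{=n}$ have $\rho(x,y)\le\epsilon_0n$.
\item[(G3)] For each $\epsilon\in(0,1)$ and $K\ge0$ there are positive integers $R_0,C$ as follows. Let $\alpha$ be a geodesic from $a$ to $o$, and $\beta$ a geodesic from $o$ to $b$, both $(\epsilon,K)$-brisk at $o$. Let $m$ be the largest index with $\beta_m\in N_{R_0}(\alpha)$. If $\dd(b,y)\le|\beta|/C$, then every geodesic from $a$ to $y$ meets $N_{C(m+1)}(o)$.
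\end{enumerate}
\end{definition}

If $\alpha\beta$ is itself a geodesic, then $m\le R_0$ in (G3).

\begin{lemma}\label{lemma:hyperbolike}
In a hyperbolike graph, $d$ is a gauge.
\end{lemma}
\begin{proof}
(G1) and (G2) are trivial. Choose $R_0$ so that each vertex on a side of a geodesic quadrilateral is within $R_0$ of a vertex on another side, and put $C=3(R_0+1)$. If $m=|\beta|$ then $d(o,y)\le2m$. Otherwise $\beta_{m+1}$ is within $R_0$ either of the given geodesic from $a$ to $y$, or of a geodesic from $b$ to $y$. In the first case we are done. In the second, $|\beta|\le m+1+R_0+|\beta|/2$, so $d(o,y)\le3(m+1+R_0)$.
\end{proof}

In \S\ref{section:gauges} we construct a gauge for every Cayley graph of an acylindrically hyperbolic group. For the rest of this section we assume only that $X$ has a gauge $\rho$.

\subsection{Cuts}

\begin{definition}[weight]
A \emph{parent} of $y$ relative to $a$ is a vertex $y'$ with an edge to $y$ and $d(a,y')=d(a,y)-1$. The \emph{weight} $w(\gamma)$ of a geodesic is the product over $i\ge1$ of the reciprocal of the number of parents of $\gamma_i$ relative to $\gamma_0$. Other paths have weight $0$.
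\end{definition}

By induction on distance, the geodesics from $a$ to $y$ have total weight $1$. If $\alpha\beta$ is a geodesic, a parent of $\beta_i$ relative to $\beta_0$ is also a parent relative to $\alpha_0$. Hence
\begin{equation}\label{eq:weight}
w(\alpha\beta)\le w(\alpha)w(\beta).
\end{equation}

Fix an integer $M\ge8K_{\epsilon_0/8}/\epsilon_0$ so large that (G2) holds for $n=M$, and
$$|X_{=M}|\le\lambda^Me^{\eta M/8},\qquad e^{\eta M/8}\ge4.$$

\begin{definition}[block and cut]
Divide a geodesic $\gamma$, from its start, into $k$ \emph{blocks} of length $M$ and a remainder of length less than $M$. A block is \emph{fast} if its ends have $\rho$-distance more than $\epsilon_0M$, and \emph{slow} otherwise. Let $s_j$ be the number of fast blocks minus the number of slow blocks among the first $j$. The time $jM$ is a \emph{cut} of $\gamma$ if $s_i\le s_j\le s_l$ whenever $0\le i\le j\le l\le k$.
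\end{definition}

Suppose $\alpha\beta$ is a geodesic and $M$ divides $|\alpha|$. Directly from the definition:
\begin{itemize}
\item[$(*)$] $|\alpha|$ is a cut of $\alpha\beta$ if and only if it is a cut of $\alpha$ and $0$ is a cut of $\beta$. In that case the cuts of $\alpha\beta$ are the cuts of $\alpha$ together with the cuts of $\beta$ shifted by $|\alpha|$.
\end{itemize}

\begin{lemma}\label{lemma:brisk}
If $i$ is a cut of $\gamma$, then $\gamma[0,i]$ and $\gamma[i,|\gamma|]$ are $(\epsilon_0/4,2M)$-brisk at $\gamma_i$.
\end{lemma}
\begin{proof}
In a run of $j$ consecutive blocks which starts or ends at a cut, at least half are fast. By (G1) the ends of the run have $\rho$-distance at least
$$\epsilon_0jM/2-\epsilon_0jM/8-K_{\epsilon_0/8}\,j\ge\epsilon_0jM/4.$$
Every vertex of $\gamma$ is fewer than $M$ steps beyond the end of such a run.
\end{proof}

\begin{lemma}[Few cuts are rare]\label{lemma:rare}
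For each $c$, the geodesics of length $n$ which start at a given vertex and have at most $c$ cuts have total weight $O(2^{-n/M}\lambda^n)$.
\end{lemma}
\begin{proof}
Suppose $b$ of the $k$ blocks are slow. Then $s_k=k-2b$, so at least $k-2b$ indices $j\ge1$ give a new maximum of $s$. Thus at most $2b$ indices have $s_j<\max_{i\le j}s_i$. Reversing time, at most $2b$ have $s_j>\min_{l\ge j}s_l$. So there are at least $k+1-4b$ cuts, and $b\ge(k-c)/4$.

The slow blocks from any vertex have total weight at most $\lambda^Me^{-\eta M}$, and the fast blocks at most $\lambda^Me^{\eta M/8}$. Use \eqref{eq:weight}, and sum over the at most $2^k$ patterns of fast and slow. The total weight is at most
$$|X_M|\,2^k\lambda^{Mk}e^{\eta Mk/8}e^{-\eta M(k-c)/4}\le|X_M|\,e^{\eta Mc/4}\,2^{-k}\lambda^{Mk}.\qedhere$$
\end{proof}

\subsection{Renewal}

Let $R_0,C$ be given by (G3) for $(\epsilon_0/4,2M)$, and put
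$$R=\max\bigl(C(R_0+1),\,2\kappa^2C+2\kappa\bigr).$$

\begin{lemma}[Profile at a cut determines the future]\label{lemma:future}
Let $\alpha$ be a geodesic from $x$ to $o$ such that $|\alpha|$ is a cut of $\alpha$, and let $f$ be the $R$-profile of $o$. Let $\beta$ be a geodesic from $o$ such that $0$ is a cut of $\beta$.
\begin{enumerate}
\item The ratio $w(\alpha\beta)/w(\alpha)$ is a $G$-invariant function $W(f,\beta)\le w(\beta)$ of $f$ and $\beta$ alone.
\item If $W(f,\beta)>0$ and $|\beta|\ge Cr$, then the $r$-profile of the end of $\beta$ is determined, $G$-equivariantly, by $f$ and $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\hat f(y)=\min\{f(q)+d(q,y):q\in N_R(o)\}$. Then
\begin{equation}\label{eq:future}
d(x,y)=|\alpha|+\hat f(y)
\end{equation}
whenever some geodesic from $x$ to $y$ meets $N_R(o)$. Suppose that $\alpha\beta[0,i]$ is a geodesic. By Lemma~\ref{lemma:brisk} and (G3), equation \eqref{eq:future} holds on $N_{i/C}(\beta_i)$. Taking $i=|\beta|$ proves (2).

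It also follows that \eqref{eq:future} holds on $N_{2\kappa}(\beta_i)$: either $i\ge2\kappa C$, or this set lies in $N_R(o)$. The set contains $\beta_{i+1}$ and every vertex with an edge to $\beta_{i+1}$. So $\hat f$ decides whether $\alpha\beta[0,i+1]$ is a geodesic, and if it is, gives the number of parents of $\beta_{i+1}$ relative to $x$. Induction on $i$ and \eqref{eq:weight} prove (1).
\end{proof}

\begin{definition}[mark, stem and link]
The first \emph{mark} of a geodesic is its first cut. Each further mark is the first cut at least $CR$ steps after the previous mark. A \emph{stem} is a geodesic from $x$ whose final time is a mark, and a \emph{head} is a stem with only one mark. A \emph{link} is a geodesic with exactly two marks, at its initial and final times. The \emph{state} of a stem is the $G$-orbit of the pair formed by its endpoint and the $R$-profile there.
\end{definition}

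There are finitely many states. By $(*)$, a stem which is not a head is uniquely a stem followed by a link. Conversely, a stem followed by a link is a stem whenever it is a geodesic.

\begin{proposition}\label{proposition:polynomial}
There are $p\ge1$ and $\theta<1$ so that, for each local function $\Phi$, there are polynomials $Q_e$, $e\in\Z/p$, with
$$\sum_{y\in X_{=n}}\Phi(y)=Q_{n\bmod p}(n)\lambda^n+O\bigl((\theta\lambda)^n\bigr).$$
\end{proposition}
\begin{proof}
Let $U_i(t)$ and $H_i(t)$ be the sums of $w(\alpha)t^{|\alpha|}$ over the stems and the heads of state $i$. Choose a representative $(o,f)$ of $i$. Let $A_{ij}(t)$ be the sum of $W(f,\beta)t^{|\beta|}$ over the links from $o$ which lead to state $j$. This is well-defined by Lemma~\ref{lemma:future}, since links have length at least $CR$. We get $U=H+UA$, with $U,H$ row vectors, and so $U=\sum_kHA^k$.

Let $\Phi$ have radius $r$. Call a geodesic $\beta$ a \emph{tail} if $|\beta|\ge Cr$ and $0$ is its only mark in $[0,|\beta|-Cr]$. Call a geodesic $\gamma$ from $x$ \emph{exceptional} if it has no mark in $[0,|\gamma|-Cr]$. By $(*)$, the other geodesics from $x$ are, in a unique way, the geodesic concatenations of a stem and a tail. By Lemma~\ref{lemma:future}, the value of $\Phi$ at the end of such a concatenation depends only on the profile $f$ at the junction and on the tail $\beta$. Let $V_i(t)$ be the sum over tails of this value times $W(f,\beta)t^{|\beta|}$. Let $E(t)$ be the sum of $w(\gamma)\Phi(\gamma_{|\gamma|})t^{|\gamma|}$ over exceptional $\gamma$. Then
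\begin{equation}\label{eq:renewal}
\sum_y\Phi(y)t^{d(x,y)}=H(t)\bigl(I-A(t)\bigr)^{-1}V(t)+E(t).
\end{equation}
Heads, links, tails and exceptional geodesics have at most $CR+Cr+1$ cuts. By Lemma~\ref{lemma:rare}, the series $H,A,V,E$ all converge for $|t|<2^{1/M}/\lambda$. So \eqref{eq:renewal} is meromorphic on this disk, and its poles are zeros of $\det(I-A(t))$. This determinant does not depend on $\Phi$, and equals $1$ at $t=0$.

Let $0<t<1/\lambda$. Then $\sum_jU_j(t)\le\sum_n|X_{=n}|t^n<\infty$. Each state $i$ belongs to some stem, so $(HA^k)_i(t)>0$ for some $k$. It follows that $\sum_kA(t)^k$ converges. Hence $A(t)$ has spectral radius less than $1$, and the determinant has no zero with $|t|<1/\lambda$. By continuity, $A(1/\lambda)$ has spectral radius at most $1$.

Suppose the determinant vanishes at $\zeta/\lambda$, where $|\zeta|=1$. Then $B(\zeta/\lambda)v=v$ for some non-zero irreducible diagonal block $B$ of $A$ and some $v\ne0$. So $|v|\le B(1/\lambda)|v|$ entrywise. Pairing with a positive left Perron--Frobenius eigenvector of $B(1/\lambda)$ shows that equality holds, and so no entry of $v$ is zero. Equality in the triangle inequality gives
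$$\zeta^nv_j/|v_j|=v_i/|v_i|$$
whenever $t^n$ occurs in $B_{ij}$. Such exponents are positive, so going around a cycle of states shows that $\zeta$ is a root of unity.

There are finitely many such $\zeta$; choose $p$ with $\zeta^p=1$ for all of them. Choose $\theta\in(2^{-1/M},1)$ so that the determinant has no zero with $1/\lambda<|t|\le1/(\theta\lambda)$. Now subtract the principal parts from \eqref{eq:renewal} and apply Cauchy's estimate.
\end{proof}

\subsection{The poles are simple}

\begin{proposition}\label{proposition:exponential}
If $\lambda>1$ then $|X_{=n}|=O(\lambda^n)$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{proposition:polynomial} to $\Phi=1$, and let $k$ be the largest degree of the $Q_e$. Then $|X_n|=O(n^k\lambda^n)$. Let $n$ range over the large members of a residue class where this degree is attained. There are constants $c_1,C_1>0$ with
\begin{equation}\label{eq:regular}
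|X_{=n}|\ge c_1n^k\lambda^n,\qquad|X_{=n-i}|\le C_1\lambda^{-i}|X_{=n}|\quad(0\le i\le n).
\end{equation}

There are $|X_{=n}|^2$ pairs $(o,b)$ with $d(x,o)=d(o,b)=n$. For each $o$ choose a geodesic $\alpha$ from $x$ to $o$, and for each pair choose a geodesic $\beta$ from $o$ to $b$. If $\alpha$ is not $(\epsilon_0,K)$-brisk at $o$, then $\rho(\alpha_{n-i},o)\le\epsilon_0i$ for some $i>K$. For large $K$, by (G2) and \eqref{eq:regular}, the proportion of such pairs is at most $C_1\sum_{i>K}e^{-\eta i}$. The same holds for $\beta$. Fix $K$ so that this bound is at most $1/4$, and let $R_0',C'$ be given by (G3) for $(\epsilon_0,K)$.

If $\beta_i\in N_{R_0'}(\alpha_{n-j})$ then $j\le R_0'+\kappa i$. So the proportion of pairs for which the index $m$ of (G3) exceeds $m_0$ is at most
$$C_1|N_{R_0'}|\sum_{i>m_0}(R_0'+\kappa i+1)\lambda^{-i}.$$
Fix $m_0$ so that this is at most $1/4$, and put $R'=C'(m_0+1)$.

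For at least a quarter of the pairs, every geodesic from $x$ to $b$ meets $N_{R'}(o)$. It does so at a time within $R'$ of $n$. Thus $b\in X_{2n}$ determines $o$ up to $(2R'+1)|N_{R'}|$ choices, and $|X_{=n}|^2=O(|X_{2n}|)$. This gives $n^{2k}=O(n^k)$, so $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:periodicity}]
By Lemma~\ref{lemma:hyperbolike} or Theorem~\ref{theorem:gauge} below, $X$ has a gauge. Local functions are bounded, so by Proposition~\ref{proposition:exponential} the polynomials in Proposition~\ref{proposition:polynomial} are constant. We may increase $\theta$ so that $\theta\lambda>1$. This proves (1).

For (2), choose a base vertex in $Y$. There is $r$ so that an embedding which takes it to $y$ has image in $N_r(y)$. Let $\Phi_j(y)$ count these embeddings on whose image the $r$-profile of $y$ is at most $j$. This is a local function, equal to a constant $e_Y\ge1$ for $j\ge r$, and
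$$(Y|X_n)=\sum_{j=0}^n\ \sum_{y\in X_{=n-j}}\Phi_j(y).$$
Now (1) gives the formula. The function $c_Y$ is positive since $(Y|X_n)\ge|X_{n-r}|\ge\lambda^{n-r}$.
\end{proof}

\section{Gauges for acylindrically hyperbolic groups}\label{section:gauges}

Let $X$ be a Cayley graph of an acylindrically hyperbolic group $G$. By Balasubramanya \cite{Ba}, $G$ has a generating set $Z$, usually infinite, whose undirected Cayley graph is quasi-isometric to a tree, and on which $G$ acts acylindrically and non-elementarily. Adding $S$ to $Z$ preserves these properties. Let $\rho\le d$ be the word metric of $Z\cup Z^{-1}$.

\begin{theorem}[Gauge]\label{theorem:gauge}
The metric $\rho$ is a gauge.
\end{theorem}

Properties (G1) and (G2) are versions of the anchored length estimate and the growth gap of Ding and Yang \cite{DY}, who work with symmetric $S$ and a projection complex. We give direct proofs in a tree; the proof of (G2) follows their insertion argument. Lemma~\ref{lemma:divergence} is a form of the superlinear divergence used by Mathieu and Sisto \cite{MS}.

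\subsection{Crossing a tree}

The next lemma is known; see Kerr \cite{Ke}.

\begin{lemma}\label{lemma:tree}
There are a simplicial tree $T$, a constant $\Delta$, and a map $\pi$ from $G$ to the vertices of $T$, with $\rho(y,z)-\Delta\le d_T(\pi y,\pi z)\le\rho(y,z)$.
\end{lemma}
\begin{proof}
Work in the Cayley graph of $Z$. Call $y,y'$ equivalent if they are at the same distance $n$ from $1$, and are joined by a path of vertices at distance at least $n$ from $1$. Join two classes if they contain adjacent vertices. Each class other than $\{1\}$ has exactly one neighbor on the previous level, and none on its own. So the quotient is a tree, and the quotient map $\pi$ is $1$-Lipschitz.

By hyperbolicity, a geodesic between equivalent $y,y'$ contains a point at distance $n-\rho(y,y')/2+O(1)$ from $1$. In a quasi-tree every path from $y$ to $y'$ passes within bounded distance of this point. So the classes have diameter at most some $\Delta$. For the lower bound, follow geodesics from $y$ and $z$ toward $1$ until they reach a common class.
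\end{proof}

The map $\pi$ need not be equivariant. It sends a path $\sigma$ in $X$ to a walk in $T$, possibly with pauses. Let $J(\sigma)$ be the segment of $T$ between the ends of this walk. The walk makes its first visits to the vertices of $J(\sigma)$ in order. The \emph{crossing} of a subsegment of $J(\sigma)$ is the subpath of $\sigma$ between the first visits to its two ends. Subsegments with disjoint interiors have crossings with disjoint interiors.

\begin{lemma}[Short crossings are close]\label{lemma:crossing}
There is an integer $D\ge1$, and for each $L$ an integer $R(L)$, with the following property. If $\sigma,\sigma'$ are paths of length at most $L$ whose images in $T$ share a segment of length $D$, then $\sigma\cup\sigma'$ has $\dd$-diameter at most $R(L)$.
\end{lemma}
\begin{proof}
Take $D$ from the definition of acylindricity with $r=2\Delta$. There are $u,u'\in\sigma$ and $v,v'\in\sigma'$ with $\rho(u,v),\rho(u',v')\le\Delta$ and $\rho(v,v')\ge D$. These conditions are $G$-invariant, so we may assume $u=1$. Then $u'$ and $h=v^{-1}v'$ lie in the finite set $N_{\kappa L}(1)$. Fix them. If $v_0$ and $v$ both satisfy the conditions, then $vv_0^{-1}$ moves both $v_0$ and $v_0h$ by at most $2\Delta$. So there are only finitely many possible $v$.
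\end{proof}

\begin{lemma}\label{lemma:divergence}
For each $e>0$ there is $R_0$ so that any two paths $\sigma,\sigma'$ at $\dd$-distance more than $R_0$ satisfy
$$|J(\sigma)\cap J(\sigma')|\le e(|\sigma|+|\sigma'|)+D.$$
\end{lemma}
\begin{proof}
Take $L\ge D/e$ and $R_0=R(L)$. Divide the intersection into segments of length $D$ and a remainder. By Lemma~\ref{lemma:crossing}, each segment has a crossing of length more than $L$ in $\sigma$ or in $\sigma'$. So there are at most $(|\sigma|+|\sigma'|)/L$ segments.
\end{proof}

\subsection{Proof of (G1)}

Call $\gamma[n_{i-1},n_i]$ the $i$-th \emph{piece}. Put $z_i=\pi(\gamma_{n_i})$ and $J_i=[z_{i-1},z_i]$, and root $T$ at $z_0$. The segment $J_i$ goes toward the root for some distance $b_i$, and then away from it. Hence
$$\sum_i|J_i|=d_T(z_0,z_k)+2\sum_ib_i.$$

A \emph{post} is a vertex of $T$ whose height is a positive multiple of $D$. Its \emph{rung} is the segment of length $D$ from it toward the root. Piece $i$ \emph{enters} the posts in $[z_0,z_i]\setminus[z_0,z_{i-1}]$, and \emph{leaves} those in $[z_0,z_{i-1}]\setminus[z_0,z_i]$. It leaves at least $b_i/D-1$ posts. The entries and exits of a given post alternate, starting with an entry. Pair each exit with the preceding entry, and let $\nu$ be the number of pairs.

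The segment $J_i$ contains the rungs of all but at most one of the posts which piece $i$ enters, and of all but at most one of those it leaves. These rungs have disjoint interiors. So, after discarding at most $2k$ pairs, each pair gives two crossings of one rung, by pieces $i<j$, and all these crossings have disjoint interiors in $\gamma$.

Fix $L$. At most $n/L$ pairs have a crossing longer than $L$. For any other pair, Lemma~\ref{lemma:crossing} shows that the two crossings start at most $R(L)$ steps apart, because $\gamma$ is a geodesic. So the second starts in $[n_{j-1},n_{j-1}+R(L)]$. Thus $\nu\le2k+n/L+k(R(L)+1)$, and
$$\sum_i\rho(\gamma_{n_{i-1}},\gamma_{n_i})\le\sum_i|J_i|+\Delta k\le\rho(\gamma_0,\gamma_n)+2D(\nu+k)+\Delta k.$$
Taking $L\ge2D/\epsilon$ proves (G1). \qed

\subsection{Proof of (G2)}

Write $(a|b)_c$ for the Gromov product of $\pi a,\pi b$ at $\pi c$, and put $h(y)=d_T(\pi1,\pi y)$. This product differs from the Gromov product for $\rho$ by at most $\Delta$.

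The action has three independent loxodromic elements \cite[Theorem 1.1]{Os}. Let $f_1,f_2,f_3$ be positive powers of them. For $i\ne j$, the $\rho$-Gromov products at $1$ of $f_i,f_j$, and of $f_i^{-1},f_j^{-1}$, are bounded independently of the powers. By hyperbolicity, a given element has large product with at most one $f_i$, and with at most one $f_i^{-1}$. So there is $E$, independent of the powers, such that for all $y,g\in G$ some $f\in\{f_1,f_2,f_3\}$ satisfies
\begin{equation}\label{eq:extension}
(1|yf)_y\le E,\qquad(y|yfg)_{yf}\le E.
\end{equation}
Choose the powers so that $\rho(1,f_i)\ge4E+D+\Delta$. Put $L=\max_id(1,f_i)$ and $Q=|N_{R(L)}|$. Define
$$\epsilon_0=\frac1{18\,Q\,|X_L|},\qquad\mu=\frac{\epsilon_0}{2(K_{\epsilon_0}+L)},\qquad k=\lfloor\mu n\rfloor.$$

Let $\mathcal S$ be the set of $g\in X_{=n}$ with $\rho(1,g)\le\epsilon_0n$, and fix a geodesic word for each. Splitting the word after $k$ of its $n$ letters gives $g=g_0g_1\cdots g_k$, in $\binom nk$ ways. Put
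$$y_1=g_0,\qquad y_j'=y_jf,\qquad y_{j+1}=y_j'g_j\qquad(1\le j\le k),$$
where at each step $f$ satisfies \eqref{eq:extension} for $y_j$ and $g_j$. Let $P=y_{k+1}\in X_{n+Lk}$.

By \eqref{eq:extension} we have $h(y_j')\ge h(y_j)+2E+D$ and $(1|y_j)_{y_j'}>E$. Since $T$ is a tree, the second inequality in \eqref{eq:extension} then gives $(1|y_{j+1})_{y_j'}\le E$, and so $h(y_{j+1})\ge h(y_j')-E$. Now consider the sequence $y_1,y_1',y_2,\dots,y_{k+1}$. Consecutive terms $u,v$ have $(u|v)_1\ge h(u)-E$, and every term after $u$ has height at least $h(u)-E$. The ultrametric inequality in $T$ gives
$$(y_j'|P)_1\ge h(y_j')-2E\ge h(y_j)+D.$$
Also $(y_j|P)_1\le h(y_j)$. So a geodesic from $y_j$ to $y_j'$, which has length at most $L$, covers the part of $[\pi1,\pi P]$ between heights $h(y_j)$ and $h(y_j)+D$. By Lemma~\ref{lemma:crossing}, $P$ and $h(y_j)$ determine $y_j$ up to $Q$ choices.

The heights $h(y_j)$ increase strictly. By (G1), for large $n$,
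$$h(y_j)\le\sum_i\rho(1,g_i)+Lk\le2\epsilon_0n+K_{\epsilon_0}(k+1)+Lk\le3\epsilon_0n-1.$$
So the list of heights has at most $\binom{\lfloor3\epsilon_0n\rfloor}k\le(3\epsilon_0)^k\binom nk$ possible values. The points $P,y_1,\dots,y_k$ and the $k$ choices of $f$ determine every $g_j$. They therefore determine $g$ and, through the word lengths of the $g_j$, the splitting. Hence
$$|\mathcal S|\binom nk\le|X_n|\,|X_L|^k\,(3Q)^k(3\epsilon_0)^k\binom nk,$$
that is, $|\mathcal S|\le2^{-k}|X_n|$. This proves (G2) for any $\eta<\mu\log2$. \qed

\subsection{Proof of (G3)}

Put $e=\epsilon/7$, and take $R_0$ from Lemma~\ref{lemma:divergence}. We shall choose $C\ge1/e$. Implied constants depend on $\epsilon$ and $K$, but not on $C$.

Let $\sigma$ be a geodesic from $a$ to $y$, and let $u$ be its last vertex in $N_{R_0}(\alpha)$. Choose $u'\in\alpha$ within $R_0$ of $u$, say $i$ steps before $o$. Let $v$ be the first vertex of $\sigma$, from $u$ onward, in $N_{R_0}(\beta)$, and choose $\beta_j$ within $R_0$ of it. If there is no such vertex, put $v=y$ and $j=|\beta|$. In both cases $\dd(v,\beta_j)\le R_0+ej$. Let $\omega$ be the subpath of $\alpha\beta$ from $u'$ to $\beta_j$, which has length $i+j$.

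The segments $[\pi u',\pi o]$ and $[\pi o,\pi\beta_j]$ overlap in length at most $m+1+e(i+j)+D$. This is clear if $j\le m$. Otherwise it follows from Lemma~\ref{lemma:divergence}, applied to $\beta[m+1,j]$ and the part of $\alpha$ after $u'$. Briskness now gives
$$|J(\omega)|\ge(\epsilon-2e)(i+j)-2m-O(1).$$

Let $\sigma'$ be the part of $\sigma$ strictly between $u$ and $v$. It is at distance more than $R_0$ from $\omega$. Since $\sigma$ is a geodesic, $|\sigma'|\le2(i+j)+2R_0$. All but $ej+2R_0+2$ of the length of $J(\omega)$ lies in $J(\sigma')$; this remains true if $\sigma'$ is empty. By Lemma~\ref{lemma:divergence},
$$|J(\omega)|\le4e(i+j)+O(1).$$
Together the two bounds give $e(i+j)\le2m+O(1)$. So $\dd(u,o)\le R_0+\kappa i\le C(m+1)$ for a suitable $C$. This proves (G3), and with it Theorem~\ref{theorem:gauge}. \qed

\section{The limit sets $\Omega(P)$ and $\Omega(G,S)$}

\subsection{Definitions}

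Let $P(t)=\sum a_nt^n$ have eventually positive coefficients. Saito's set $\Omega(P)$ of \emph{opposite series} consists of the accumulation points, under coefficientwise convergence, of the polynomials
\begin{equation}\label{eq:opposite}
\sum_{k=0}^n\frac{a_{n-k}}{a_n}s^k.
\end{equation}
For a Cayley graph we follow \cite{Sa} and put $P_{G,S}(t)=\sum|X_n|t^n$.

Saito's finer invariant $\Omega(G,S)$ is the set of accumulation points of the free energies of the balls $X_n$. In his topological basis, indexed by the finite connected labeled graphs $Y$, the coordinates of the free energy are the \emph{densities}
$$\frac{(Y|X_n)}{|\Aut(Y)|\,|X_n|};$$
see \cite[\S2]{Sa3}. So $\Omega(G,S)$ is the set of accumulation points of the vector of all densities, in the product topology.

\begin{conjecture}[Saito {\cite[\S1 and \S12, Conjecture 4]{Sa}}]
The set $\Omega(G,S)$ is finite if $G$ is hyperbolic. It is also finite for mapping class groups with suitable generators.
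\end{conjecture}

The main theorem of \cite{CF} says that $\Omega(b_Y)$ is finite for hyperbolike graphs. We now have the following.

\begin{theorem}[Finiteness]\label{theorem:finiteness}
Let $X$ and $p$ be as in Theorem~\ref{theorem:periodicity}. Along each residue class modulo $p$, every density converges, exponentially fast. So do the coefficients of \eqref{eq:opposite}, for the growth series of balls or of spheres, and for every non-zero $b_Y$. In particular each $\Omega(b_Y)$ has at most $p$ points, and for a Cayley graph so do $\Omega(P_{G,S})$ and $\Omega(G,S)$.
\end{theorem}

\begin{corollary}\label{corollary:saito}
The set $\Omega(G,S)$ is finite for every finite generating set of every infinite hyperbolic group, and of the mapping class group of every closed orientable surface of genus at least $2$.
\end{corollary}

No assumption on dead ends is needed.

\subsection{Proof of Theorem~\ref{theorem:finiteness} and Corollary~\ref{corollary:saito}}

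By Theorem~\ref{theorem:periodicity}, each non-zero count has the form $(c(n)+O(\theta^n))\lambda^n$, with $c$ positive and $p$-periodic. Densities and the coefficients of \eqref{eq:opposite} are ratios of such counts. This proves the theorem, and the corollary unless $G$ is virtually cyclic.

If $G$ is infinite and virtually cyclic, take $Z=S$ in \S\ref{section:gauges}. The proofs of (G1) and (G3) use only an acylindrical action on a quasi-tree, and (G2) is trivial. So Proposition~\ref{proposition:polynomial} applies with $\lambda=1$, and gives $|X_{=n}|=o(|X_n|)$. Since $e_Y|X_{n-r}|\le(Y|X_n)\le e_Y|X_n|$, every density converges, and $\Omega(G,S)$ is a point. \qed

\smallskip
The same argument shows that $\Omega(b_Y)$ is a point for an infinite hyperbolike graph with $\lambda=1$.

\section{Oscillation}

Mach\`i found that the balls of $\Z/2*\Z/3$, with generators $a,b,b^{-1}$, have sizes
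\begin{equation}\label{eq:machi}
\beta(2k)=7\cdot2^k-6,\qquad\beta(2k+1)=10\cdot2^k-6;
\end{equation}
see \cite[\S3.3]{Sa2}. So one cannot take $p=1$ in general. We show that $p$ cannot be bounded, and that some hypothesis on the group is necessary.

\subsection{Every period occurs}

\begin{theorem}\label{theorem:every}
For every $p\ge1$ there is a non-elementary virtually free group $G$, with a finite symmetric generating set $S$, such that $\Omega(P_{G,S})$ has exactly $p$ points.
\end{theorem}

The idea is to arrange geodesics in parallel lanes, indexed by a finite plane which turns by a fixed amount at each step. Each end of a geodesic singles out a line in this plane, and the length depends on whether the two lines agree.

\begin{proof}
For $p=1$ take a free group with a basis. Let $p\ge2$. Choose an odd prime $N\equiv1\pmod p$, and $\zeta\in\F_N^*$ of order $p$. On $K=\F_N^2$ consider the reflections
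$$\sigma_A(u,v)=(v,u),\qquad\sigma_B(u,v)=(\zeta v,\zeta^{-1}u),$$
with eigenlines $K_A^\pm$ and $K_B^\pm$. They generate a dihedral group whose $p$ reflections have distinct $(-1)$-eigenlines.

Put $C=K\times Z_A\times Z_B$, where $Z_A\cong Z_B\cong\Z/2$, and let $C_A=K_A^-\times Z_A$. This is cyclic of order $2N$. Choose a prime $r\equiv1\pmod{2N}$, embed $C_A$ in $\F_r^*$, and put
$$A=(\F_r\rtimes C_A)\times K_A^+\times Z_B\supset C.$$
In the affine group $\F_r\rtimes C_A$, the subgroup $C_A$ is malnormal, and each of its other double cosets contains an involution $t\mapsto b-t$. Choose one in each, forming a set $I_A$. Every element of $A\setminus C$ is then uniquely $asc$ with $a\in C_A$, $s\in I_A$, $c\in C$. Put
$$S_A=\{kskz:k\in K_A^-,\ s\in I_A,\ z\in Z_B\}=S_A^{-1}.$$
Define $C_B,B,I_B,S_B$ by exchanging the letters $A$ and $B$. Finally let
$$G=A*_CB,\qquad S=(S_A\cup S_B\cup C_A\cup C_B)\setminus\{1\}.$$

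Each $g\in G$ has a unique normal form $a_1s_1\cdots a_ns_nc$, whose syllables $a_js_j$ alternate between the types $A$ and $B$. Assume $n>p$. Put $g_j=a_1s_1\cdots a_js_j$ and $E_j=g_jC$, and let $\sigma_j$ be the reflection of the type of syllable $j$. Use superscripts $K,A,B$ for the three coordinates on $C$. If syllable $j$ has type $A$, then $g_{j-1}u$ is adjacent to $g_jv$ exactly when $u^{-1}a_js_jv\in S_A$, that is, when
\begin{equation}\label{eq:lane}
u^A=a_j^A,\qquad v^A=0,\qquad v^K=\sigma_j(u^K-a_j^K).
\end{equation}
There is no condition on $u^B$ or $v^B$. Type $B$ is symmetric.

The last equation identifies the $K$-coordinate on each $E_j$ with that on $E_0$. Call the resulting element of $K$ the \emph{lane} of a vertex. For $j\in\Z$ let $\ell_j$ be the $(-1)$-eigenline of $(\sigma_1\sigma_2)^{j-1}\sigma_1$. Then $\ell_i=\ell_j$ exactly when $i\equiv j\pmod p$. Suppose syllable $j$ has type $A$. A letter of $C_A$, applied in $E_{j-1}$ or $E_j$, can change the lane by any element of $\ell_j$, and can simultaneously change the $A$-coordinate or not. A letter of $C_B$ applied there preserves the $A$-coordinate, and changes the lane by an element of $\ell_{j-1}$ or $\ell_{j+1}$. Any word in $S_A\cup C_A$ which joins two points of $E_{j-1}\cup E_j$ changes the lane by an element of $\ell_j$, since its letters are killed by the projection $A\to K_A^+$.

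Let $\xi$ be the lane of $g$. Let $e\in\{0,1\}$ be the $\Z/2$-coordinate of $a_1$, and $e'$ the $\Z/2$-coordinate of $c$ which has the type of the last syllable. We claim that the word length of $g$ exceeds $n$ by the following amount.
$$\begin{array}{c|l}
(e,e')&\text{excess}\\\hline
(0,0)&0\text{ if }\xi=0;\ \ 1\text{ if }0\ne\xi\in\bigcup_j\ell_j;\ \ 2\text{ otherwise}\\
(1,0)&1\text{ if }\xi\in\ell_1;\ \ 2\text{ otherwise}\\
(0,1)&1\text{ if }\xi\in\ell_n;\ \ 2\text{ otherwise}\\
(1,1)&2\text{ if }\xi\in\ell_1+\ell_n;\ \ 3\text{ otherwise}
\end{array}$$

For the upper bounds, note that consecutive edges \eqref{eq:lane} constrain different $\Z/2$-coordinates at their common vertex, so they can always be joined. Insert one letter of $C_A\cup C_B$ at the start if $e=1$, and one at the end if $e'=1$. Insert further such letters to reach the lane $\xi$, using that any two distinct lines span $K$.

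For the lower bounds, recall that $E_0,\dots,E_n$ are consecutive edges of the Bass--Serre tree, so a path from $1$ to $g$ visits each of them. Split it at its first visits to $E_1,\dots,E_n$. This gives $n$ pieces of length at least $1$, and a final piece which may be empty. Call letters beyond these minimal lengths \emph{extra}. A piece with no extra letter preserves the lane. If piece $j$ has type $A$ and one extra letter, it is either a word in $S_A\cup C_A$, or a letter of $C_B$ followed by an edge \eqref{eq:lane}. So any piece with one extra letter, including the final piece, changes the lane by an element of one of the lines.

If $e=1$, then \eqref{eq:lane} forces an extra letter in the first piece. If there is only one, both letters of the piece have the type of the first syllable, and the change of lane lies in $\ell_1$. Likewise $e'=1$ forces an extra letter in the $n$-th or final piece. If there is only one, all letters of these two pieces have the type of the last syllable, and the change lies in $\ell_n$. The claim follows.

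Put $\lambda=r-1$. There are $2\lambda^n|C|$ elements with $n$ syllables, and each triple $(e,e',\xi)$ occurs $2\lambda^n$ times. So the distribution of the excess does not depend on $n$, with one exception. When $n\equiv1\pmod p$ we have $\ell_1=\ell_n$, and $2(N^2-N)\lambda^n$ elements have excess $3$ instead of $2$. These are missing from the ball of radius $n+2$. Therefore, for some $c_0>0$,
$$|X_m|=c(m)\lambda^m+O(1),\qquad c(m)=\begin{cases}c_0-2(N^2-N)\lambda^{-2}&m\equiv3\pmod p,\\c_0&\text{otherwise.}\end{cases}$$
The $p$ shifts of $c$ are pairwise non-proportional. So the limits $\sum_k\lambda^{-k}s^kc(m-k)/c(m)$ of \eqref{eq:opposite} take exactly $p$ values.
\end{proof}

\subsection{Infinitely many opposite series}

\begin{theorem}\label{theorem:infinite}
There is a group $G$, with a finite symmetric generating set $S$, such that $\Omega(P_{G,S})$ is infinite.
\end{theorem}

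We first construct a group whose growth is nearly a \emph{sum} of two prescribed growth functions.

\begin{lemma}\label{lemma:sum}
For $i=1,2$ let $T_i\ni1$ be a finite symmetric generating set of a group $K_i$, and put $\beta_i(n)=|T_i^n|$. For each $\epsilon>0$ there are an integer $q$, and a group with a finite symmetric generating set, such that for all $n\ge1$
$$1\le\frac{|X_n|}{2q^{2n}(\beta_1(n)+\beta_2(n))}\le1+\epsilon.$$
\end{lemma}
\begin{proof}
Let $L=(\Z/q)\wr\Z$, with lamps on the edges of the line. Let $L^+$ consist of the $q$ elements which move one step to the right and change only the lamp on the edge crossed, and put $L^-=(L^+)^{-1}$. Let $G$ be the subgroup of $L\times L\times K_1\times K_2$ generated by
$$S=\bigcup_\pm\ (L^\pm\times L^\pm\times T_1\times\{1\})\cup(L^\pm\times L^\mp\times\{1\}\times T_2).$$
Words of length $n$ in which neither lamplighter turns give $2q^{2n}(\beta_1(n)+\beta_2(n))$ distinct elements. This is the lower bound.

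Now consider words of length $m\le n$. Fix a majority direction for each lamplighter, and the numbers $a,a'\le m/2$ of steps they take in the minority direction. The final position of the first is determined. Its lamps lie in an interval of length $m-a$, which has at most $a+1$ possible positions. So the first coordinate has at most $(a+1)q^{m-a}$ values, and similarly for the second. All but at most $a+a'$ letters lie in the part of $S$ given by the two majority directions; say this part involves $T_i$. With $\tau=\max(|T_1|,|T_2|)$, the last two coordinates have at most $\beta_i(n)\tau^{a+a'}$ values. Summing over the directions and over $m,a,a'$, the ratio in the lemma is at most $(1-q^{-2})^{-1}(1-\tau/q)^{-4}$ for $q>\tau$. Take $q$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:infinite}]
Grigorchuk \cite{Gr} constructed finitely generated groups $U_1,U_2$ with incomparable growth functions $u_1,u_2$. That is, for each $C$ and each $i$ there is $n\ge1$ with $u_i(n)>u_{3-i}(Cn)$. Both groups are then infinite and of subexponential growth, and $n\to\infty$ as $C\to\infty$.

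Placing disjoint balls along a geodesic gives $u_{3-i}((5j+2)n)\ge j\,u_{3-i}(2n)$. So for each $j$ there are arbitrarily large $n$ with $u_i\ge j\,u_{3-i}$ throughout $[n,2n]$. Since $\log u_i(2n)=o(n)$, we conclude that, for each $i$, there are arbitrarily long intervals, arbitrarily far out, on which $u_{3-i}/u_i$ is as small as we like and $u_i(m+1)/u_i(m)$ is as close to $1$ as we like.

Let $H=\Z/2*\Z/3$, and let $B$ be its unit ball as in \eqref{eq:machi}. Give $K_1=U_1\times H\times H$ the product of the three unit balls as generating set. Give $K_2=U_2\times H$ the product of the unit ball of $U_2$ with $B^2$. Then
$$\beta_1(m)=u_1(m)\beta(m)^2,\qquad\beta_2(m)=u_2(m)\beta(2m).$$
By \eqref{eq:machi}, $2^{-m}\beta(2m)\to7$, while $2^{-m}\beta(m)^2$ tends to $49$ for even $m$ and to $50$ for odd $m$.

Apply Lemma~\ref{lemma:sum} with $\epsilon=0.001$. The quantity $|X_{m+1}|/(2q^2|X_m|)$ is within $0.005$ of $1$ on arbitrarily long intervals, where $u_2$ dominates. It differs from $1$ by more than $0.015$ on other arbitrarily long intervals, where $u_1$ dominates. So it converges along no arithmetic progression. But Saito proved that if $\Omega(P)$ has a finite number $h$ of points, and the ratios $a_{n-1}/a_n$ are bounded away from $0$ and $\infty$, then \eqref{eq:opposite} converges along each residue class modulo $h$ \cite[\S3.2]{Sa2}. Hence $\Omega(P_{G,S})$ is infinite.
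\end{proof}

Our proof of Theorem~\ref{theorem:periodicity} does not identify the least period, and the groups in Theorem~\ref{theorem:every} have torsion. We leave the following open.

\begin{question}
Does $|X_n|/\lambda^n$ converge for every Cayley graph of a torsion-free acylindrically hyperbolic group?
\end{question}

\end{document}
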